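\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{assum}[theo]{Assumption}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lm}{\lambda_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Large deviations for the smallest singular value of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $M\times L$ matrix with independent, identically distributed isotropic rows, where $L/M\to y\in(0,1)$. We prove a full large deviation principle with speed $M$ for the smallest eigenvalue of $A^TA/M$. It holds for centered i.i.d. entries as soon as the variance is finite, and it also covers log-concave rows. The rate function only involves the one-dimensional marginals of a row. It always agrees with the Gaussian rate function near the edge of the spectrum, and we characterize the models for which the two agree everywhere. Rademacher matrices are not among them, although their largest eigenvalue has Gaussian large deviations: a pair of nearly equal columns causes a phase transition. We compute their rate function explicitly for $y\ge1/5$.
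\end{abstract}

\maketitle

\section{Introduction}

The first large deviation principles for extreme eigenvalues concerned Gaussian ensembles, where the joint law of the eigenvalues is explicit \cite{BDG}. Entries with tails heavier than Gaussian were treated in \cite{Au}, following \cite{BC}. Guionnet and Husson \cite{GH} then reached Rademacher entries by tilting the law with spherical integrals. They showed that the largest eigenvalue of Wigner and Wishart matrices has the Gaussian rate function when the entries are sharp sub-Gaussian. Non-universal rates were found for other sub-Gaussian laws in \cite{AGH,CDG}; see also \cite{HM,GHR,Han} for other models. All these results need strong information on the tails of the entries.

This article is about the other end of the spectrum of a Wishart matrix, that is, the smallest singular value of a rectangular matrix. Its limit was found by Bai and Yin \cite{BY}, then by Tikhomirov \cite{Ti} under a second moment only, and by Chafa\"i and Tikhomirov \cite{CT} for log-concave rows. There is a large literature on upper bounds for its lower tail, including \cite{LPRT,RV,FS,ALPT,Li}, but these bounds do not give the exponential rate. The rate is known for Gaussian entries \cite{KP,GNR,St}. Fey, van der Hofstad and Klok \cite{FHK} studied i.i.d. entries when the number of columns is fixed or much smaller than the number of rows. To our knowledge, no large deviation principle was available for a non-invariant model with proportional dimensions.

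We prove such a principle without any tail assumption beyond the variance, and without requiring the entries of a row to be independent. The rate function describes a competition between two mechanisms. Either the whole matrix produces a small singular value, as in the Gaussian case, or one particular combination of the columns is unusually short. The second mechanism is the only source of non-universality.

\subsection{Statement of the results}

Let $L=L_M$ satisfy $L/M\to y\in(0,1)$. For each $M$, let $X$ be a random vector in $\R^L$ with $\E XX^T=I$, and let $A$ be the $M\times L$ matrix whose rows are independent copies of $X$. We study
$$\lm=\lm(A)=\min_{|v|=1}\frac{|Av|^2}{M}.$$
We write $\lambda_\pm=(1\pm\sqrt y)^2$ for the edges of the Marchenko--Pastur law $\pi_y$. The letters $g$ and $G$ denote a standard Gaussian vector and matrix, independent of everything else.

For a unit vector $w$, the lower tail of $|Aw|^2/M$ is governed by
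$$\Lambda_w(\theta)=\ln\E e^{-\theta\ip Xw^2},\qquad H_w(s)=\sup_{\theta\ge0}\{-\theta s-\Lambda_w(\theta)\}.$$
The function $H_w$ is convex and non-increasing, and $H_w(1)=0$. For $R>0$ we also introduce the seminorm
$$\|u\|_R=\sup_{|v|\le R}\Big|\E\big[(\ip Xu-i\ip vu)\,e^{i\ip Xv}\big]\Big|,\qquad u\in\R^L.$$
It measures the failure of Gaussian integration by parts in the direction $u$. It vanishes if $X$ is standard Gaussian, and in general $\|u\|_R\le(1+R)|u|$.

\begin{assum}\label{A}\
\begin{itemize}
\item[(i)] The variables $\ip Xw^2$, for all $M$ and $|w|=1$, are uniformly integrable.
\item[(ii)] For every $R>0$, $\E\|g\|_R=o(\sqrt L)$.
\item[(iii)] For every $s\in(0,1]$, the limit $H(s)=\lim_{M}\inf_{|w|=1}H_w(s)$ exists in $[0,\infty]$.
\end{itemize}
\end{assum}

By Helly's theorem, (iii) always holds along a subsequence. The two main examples are checked in the appendix.

\begin{prop}\label{ex}
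{\rm(a)} Assumption \ref{A} holds if the coordinates of $X$ are independent with a fixed law of mean zero and variance one. In this case $H=\inf_wH_w$, the infimum being taken over the unit vectors of all dimensions.

{\rm(b)} Conditions {\rm(i)} and {\rm(ii)} hold for every sequence of centered isotropic log-concave vectors.
\end{prop}

For $0<x\le\lambda_-$ and $s\ge0$ we set
\begin{equation}\label{K}
k(x,u)=\frac12\Big(\frac{1-u}{u}-\frac y{u-x}\Big)_+\mathbf 1_{u>x},\qquad K(x,s)=\int_0^sk(x,u)\,du.
\end{equation}
We shall see that $K(x,1)$ is the Gaussian rate function
$$I_G(x)=\int_x^{\lambda_-}\frac{\sqrt{(\lambda_--t)(\lambda_+-t)}}{2t}\,dt.$$

\begin{theo}\label{main}
Under Assumption \ref{A}, the law of $\lm$ satisfies a large deviation principle with speed $M$ and good rate function $I$, where
\begin{equation}\label{I}
I(x)=\inf_{0<s\le1}\{H(s)+K(x,s)\}\qquad\text{for }0<x\le\lambda_-,
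\end{equation}
$I(0)=\lim_{x\downarrow0}I(x)$, and $I=+\infty$ outside $[0,\lambda_-]$. Moreover, for $0<x<\lambda_-$,
\begin{equation}\label{tail}
\lim_{M\to\infty}\frac1M\ln\Pp(\lm\le x)=-I(x).
\end{equation}
\end{theo}

The choice $s=1$ shows that $I\le I_G$. The next result says exactly when there is equality. Let
$$\Gamma_y(s)=\frac12\int_s^1\Big(\frac{1-y}u-1\Big)_+du=\sup_{\theta\ge0}\Big\{-\theta s+\frac{1-y}2\ln(1+2\theta)\Big\},\quad 0<s\le 1.$$

\begin{theo}\label{trans}
Under Assumption \ref{A}, there is $x_c\in[0,\lambda_-)$ such that $I=I_G$ on $[x_c,\lambda_-]$ and $I<I_G$ on $(0,x_c)$. We have $x_c=0$ if and only if $H\ge\Gamma_y$ on $(0,1]$. A sufficient condition, which is also necessary for i.i.d. entries, is
\begin{equation}\label{sharp}
\E e^{-\theta\ip Xw^2}\le(1+2\theta)^{-(1-y)/2}\qquad\text{for all }M,\ |w|=1,\ \theta\ge0.
\end{equation}
\end{theo}

Thus \eqref{sharp} plays the role at the lower edge that sharp sub-Gaussianity plays at the upper edge.

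\begin{cor}\label{cor}
{\rm(a)} If the entries are i.i.d. and their law has an atom, then $x_c>0$ for every $y$.

{\rm(b)} There is an absolute constant $y_1<1$ such that, for $y\ge y_1$ and for all centered isotropic log-concave rows, $\lm$ satisfies the same large deviation principle as in the Gaussian case.
\end{cor}

Finally we turn to Rademacher entries. Let $h(p)=-p\ln p-(1-p)\ln(1-p)$. The function $\ln2-h(s/2)$ equals $H_w(s)$ for $w=(e_1-e_2)/\sqrt2$. It is the cost of making two columns agree except in a proportion $s/2$ of the rows.

\begin{theo}\label{rad}
Let the entries of $A$ be independent uniform signs. If $y\ge1/5$, then for all $0<x\le\lambda_-$,
\begin{equation}\label{Irad}
I(x)=\min_{0\le s\le1}\Big\{\ln2-h\Big(\frac s2\Big)+K(x,s)\Big\}.
\end{equation}
For every $y\in(0,1)$ we have $0<x_c<\lambda_-$ and $I(0)=\ln2$, and \eqref{Irad} holds both for $x\ge x_c$ and for $x$ small enough.
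\end{theo}

\begin{rem}
For $y<1/5$ we do not prove \eqref{Irad} in the intermediate range of $x$, where $I$ is only given by \eqref{I}. The cases $y\in\{0,1\}$, and the speed of the super-exponentially rare deviations above $\lambda_-$, are not addressed.
\end{rem}

\subsection{Scheme of the proof}

Assumption \ref{A} is in force until the appendix. Theorem \ref{main} follows from four statements.

\begin{lemma}\label{right}
For $x>\lambda_-$, $\ \frac1M\ln\Pp(\lm\ge x)\to-\infty$.
\end{lemma}

\begin{prop}\label{ub}
For $0<x<\lambda_-$, $\ \limsup_M\frac1M\ln\Pp(\lm\le x)\le-I(x)$.
\end{prop}

\begin{prop}\label{lb}
For $0<x<x'<\lambda_-$, $\ \liminf_M\frac1M\ln\Pp(\lm\le x')\ge-I(x)$.
\end{prop}

\begin{lemma}\label{reg}
$I$ is continuous and strictly decreasing on $(0,\lambda_-]$, and $I(\lambda_-)=0$.
\end{lemma}

Indeed, the last three give \eqref{tail}. Together with Lemma \ref{right}, this gives the upper bound for closed sets and shows that $\lm\to\lambda_-$ in probability. As $I$ is strictly decreasing, $\Pp(x-\delta<\lm\le x)$ is equivalent to $\Pp(\lm\le x)$ for $0<x<\lambda_-$, which gives the lower bound at such $x$. At $x=0$ we use $\Pp(\lm\le\delta)\ge e^{-M(I(0)+o(1))}$.

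To prove the two propositions we compare $A$ with a matrix that is Gaussian except for one column. We first split every vector into a part taken from a small set and an almost orthogonal part which behaves as a Gaussian direction.

\begin{lemma}\label{split}
For all $R,\eps>0$ there is a set $\mathcal W$ of $e^{o(L)}$ vectors of norm at most $2$ such that every $v$ with $|v|\le2$ can be written $v=w+u$ with
$$w\in\mathcal W,\qquad\|u\|_R\le\eps,\qquad|\ip wu|\le\eps.$$
\end{lemma}

Next we replace $Au$ by $Gu$, where $G$ is $M\times L$. The error must be multiplicative, since the probabilities involved are exponentially small.

\begin{prop}\label{repl}
Given $C,D,\delta>0$, there are $R>0$ and $\eps\in(0,\delta]$, depending only on these three numbers, with the following property. Let $|w|\le2$, and let $\mathcal P$ be a non-empty set of at most $e^{CM}$ pairs $(t,u)$ satisfying $|t|\le1$, $|u|\le4$, $\|u\|_R\le\eps$ and $|\ip wu|\le\eps$. Put
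$$m=\min_{\mathcal P}\frac{|tAw+Au|^2}M,\qquad\tilde m=\min_{\mathcal P}\frac{|tAw+Gu|^2}M.$$
Then, for every $x$,
$$\Pp(m\le x)\le e^{\delta M}\big(\Pp(\tilde m\le x+\delta)+e^{-DM}\big),$$
and the same inequality holds with $m$ and $\tilde m$ exchanged.
\end{prop}

It remains to solve a Gaussian problem. Let $p_M(x,s)$ be the probability that $\lm\le x$ for a standard Gaussian matrix whose first column is replaced by a fixed vector of squared norm $sM$. By rotation invariance, the direction of this vector is irrelevant.

\begin{prop}\label{gauss}
For $0<x<\lambda_-$ and $s>0$, $\ \frac1M\ln p_M(x,s)\to-K(x,s)$.
\end{prop}

The splitting of an eigenvector into a localized and a delocalized part is the guiding idea of \cite{AGH,CDG}. Lemma \ref{split} is a coordinate-free form of it, and the use of Gaussian width as a measure of complexity is inspired by \cite{El}. Proposition \ref{repl} rests on Lindeberg's method \cite{Ch}. This method was applied to the typical value of restricted singular values in \cite{OT}, and to large deviations of the spectral radius in \cite{Han}. We also use random rounding as in \cite{Li}.

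\section{Gaussian replacement}

Let $\varphi(v)=\E e^{i\ip Xv}$. The derivative of $\varphi(v)e^{|v|^2/2}$ in the direction $u$ has modulus at most $e^{R^2/2}\|u\|_R$ on the ball of radius $R$. Hence
\begin{equation}\label{fourier}
\big|\varphi(w+u)-\varphi(w)e^{-\ip wu-|u|^2/2}\big|\le e^{R^2/2}\|u\|_R\qquad\text{if }|w|,|w+u|\le R.
\end{equation}

\subsection{Proof of Lemma \ref{split}}
Let $\mathcal K$ be the compact convex set with support function $\|\cdot\|_R$. For $\tau>0$, let $w_\tau$ be the Euclidean projection of $v$ on $\tau\mathcal K$, and let $u_\tau=v-w_\tau$. The optimality condition reads
$$c_\tau:=\ip{w_\tau}{u_\tau}=\tau\|u_\tau\|_R\ge0.$$
Since $|w_\tau|^2+|u_\tau|^2+2c_\tau\le4$, we get $|w_\tau|,|u_\tau|\le2$, $c_\tau\le2$ and $\|u_\tau\|_R\le2/\tau$. The point $(1+c_\tau/4)w_\tau$ belongs to $2\tau\mathcal K$, so
$$|u_{2\tau}|^2\le\Big|u_\tau-\frac{c_\tau}4w_\tau\Big|^2\le|u_\tau|^2-\frac{c_\tau^2}4.$$
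Therefore $c_\tau\le\eps/2$ for some $\tau=2^j\cdot4/\eps$ with $0\le j\le64/\eps^2$. For this $\tau$ we also have $\|u_\tau\|_R\le\eps/2$.

All the vectors $w_\tau$ so obtained lie in $\tau_*\mathcal K\cap\{|w|\le2\}$, where $\tau_*$ depends only on $\eps$. By Assumption \ref{A}(ii) this set has Gaussian width $o(\sqrt L)$. By Sudakov's inequality it contains an $\eta$-net $\mathcal W$ of size $e^{o(L)}$, for any fixed $\eta>0$. Moving $w_\tau$ to the net changes $\|u_\tau\|_R$ by at most $(1+R)\eta$ and $c_\tau$ by at most $4\eta$. We take $\eta$ small. \qed

\subsection{Proof of Proposition \ref{repl}}
Let $\beta=(C+D)/\delta$, and define
$$Z=\sum_{\mathcal P}e^{-\beta|tAw+Au|^2},\qquad F=\min\{1,e^{\beta xM}Z\}.$$
Define $\tilde Z$ and $\tilde F$ in the same way with $Gu$ in place of $Au$. Then
$$\mathbf 1_{m\le x}\le F\le\mathbf 1_{m\le x+\delta}+e^{-DM},$$
and likewise for $\tilde F$ and $\tilde m$. It is thus enough to prove that $e^{-\delta M}\le\E F/\E\tilde F\le e^{\delta M}$.

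We make the replacement one row at a time. Condition on all rows but one. The remaining row enters the sum through a factor
$$Y=\int e^{-\beta(t\ip Xw+\ip Xu)^2}d\pi(t,u)\quad\text{or}\quad\tilde Y=\int e^{-\beta(t\ip Xw+\ip gu)^2}d\pi(t,u),$$
where $\pi$ is a probability measure on $\mathcal P$ determined by the other rows. Up to a constant factor, the quantity to be integrated is $f(Y)$ or $f(\tilde Y)$, where
$$f(z)=\frac{\min\{1,cz\}}{\min\{1,c\}}$$
for some $c>0$. It suffices to show that $\E f(Y)/\E f(\tilde Y)\in[e^{-\delta},e^\delta]$, uniformly in $\pi$ and $c$.

By Jensen's inequality and isotropy, $\E[-\ln Y]$ and $\E[-\ln\tilde Y]$ are at most $36\beta$. Since $z\le f(z)\le1$ on $[0,1]$, both $\E f(Y)$ and $\E f(\tilde Y)$ are at least $e^{-36\beta}$. So we only have to make their difference small.

Replacing $f(z)$ by $f(\max\{z,\eta\})$ changes each expectation by at most $36\beta/\ln(1/\eta)$, by Markov's inequality. The new function is bounded by $1$ and is $1/\eta$-Lipschitz on $[0,1]$. Such functions form a compact family. By Weierstrass' theorem, it is then enough to make $|\E Y^n-\E\tilde Y^n|$ small for finitely many $n$, in a range depending only on $\beta$ and $\delta$.

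Let $(t_l,u_l)_{l\le n}$ be independent with law $\pi$, and let $\zeta_1,\dots,\zeta_n$ be independent $N(0,2\beta)$ variables. Put $V=\sum\zeta_lt_lw$ and $U=\sum\zeta_lu_l$. Since $e^{-\beta z^2}=\E e^{i\zeta_lz}$,
$$\E Y^n=\E\varphi(V+U),\qquad\E\tilde Y^n=\E\big[\varphi(V)e^{-|U|^2/2}\big].$$
If $\sum|\zeta_l|\le R/6$, then $|V|,|V+U|\le R$, $\|U\|_R\le R\eps$ and $|\ip VU|\le R^2\eps$. By \eqref{fourier},
$$|\E Y^n-\E\tilde Y^n|\le2\Pp\Big(\sum_l|\zeta_l|>\frac R6\Big)+e^{R^2/2}R\eps+e^{R^2\eps}-1.$$
We choose $R$ large, and then $\eps$ small. \qed

\section{Gaussian matrices with one prescribed column}

Let $\lambda_1\le\dots\le\lambda_L$ be the eigenvalues of $G^TG/M$. We use three classical facts.
\begin{itemize}
\item[(G1)] For $0<x<\lambda_-$, $\frac1M\ln\Pp(\lambda_1\le x)\to-I_G(x)$. See \cite{GNR,KP}, and \cite[Section 2.6.2]{AGZ} for the method.
\item[(G2)] The empirical measure of the $\lambda_j$ lies outside a given weak neighborhood of $\pi_y$ with probability at most $e^{-cM^2}$, for $M$ large \cite{HP}.
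\item[(G3)] $\Pp(\|G\|\ge\sqrt M+\sqrt L+t)\le e^{-t^2/2}$ \cite{DS}.
\end{itemize}

\subsection{Some identities}
For $x\le\lambda_-$, let $s_-(x)\le s_+(x)$ be the roots of $s^2-(1-y+x)s+x$. They satisfy
$$s_+-s_-=\sqrt{(\lambda_--x)(\lambda_+-x)},\qquad(s_+-x)(s_--x)=xy.$$
For $x>0$ we have $x<s_-\le s_+<1-y$. Put
$$\Phi_x(s)=\tfrac12\big(\ln s-s-y\ln(s-x)\big),\qquad\text{so that}\qquad\Phi_x'(s)=\frac{(s-s_-)(s_+-s)}{2s(s-x)}.$$
Then $k(x,\cdot)$ equals $\Phi_x'$ on $(s_-,s_+)$ and vanishes elsewhere. It is non-increasing in $x$, and $s_-$ is strictly increasing. As $s_\pm$ are critical points of $\Phi_x$,
\begin{equation}\label{der}
\frac d{dx}\Phi_x(s_\pm(x))=\frac y{2(s_\pm(x)-x)}.
\end{equation}
Thus $K(x,1)=\Phi_x(s_+)-\Phi_x(s_-)$ has derivative $-(s_+-s_-)/(2x)$ and vanishes at $\lambda_-$. This proves that $K(x,1)=I_G(x)$.

The Stieltjes transform of the Marchenko--Pastur law is
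\begin{equation}\label{stj}
\int\frac{d\pi_y(\lambda)}{\lambda-x}=\frac1{s_+(x)-x}.
\end{equation}
Let $U(x)=\int\ln(\lambda-x)d\pi_y(\lambda)$. Then $\frac y2U(x)=-\frac12-\Phi_x(s_+(x))$. Indeed, the two sides have the same derivative by \eqref{der} and \eqref{stj}, and their difference vanishes as $x\to-\infty$, where $s_+\to1$. For $0<x<\lambda_-$ and $s>x$, define
\begin{equation}\label{J}
J(x,s)=I_G(x)+\frac y2\big(U(x)-\ln(s-x)\big)=-\frac12-\Phi_x(s_-(x))-\frac y2\ln(s-x).
\end{equation}
With $H_G(s)=\frac12(s-1-\ln s)$, we obtain
\begin{equation}\label{JK}
J(x,s)-H_G(s)=K(x,s)\qquad\text{for }s_-\le s\le s_+.
\end{equation}
By \eqref{der}, if $s\ge s_-(x)$, then $x'\mapsto J(x',s)$ is non-increasing on $(0,x]$.

\subsection{Proof of Proposition \ref{gauss}}
Let $\sigma=|Ge_1|^2/M$. We first show that, for $s_-(x)<s<s_+(x)$,
\begin{equation}\label{joint}
\frac1M\ln\Pp(\lambda_1\le x,\ \sigma\le s)\to-J(x,s).
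\end{equation}
By rotation invariance, given the eigenvalues, the event $\{\sigma\le s\}$ has the same probability as $E=\{\sum_j(\lambda_j-s)g_j^2\le0\}$.

\emph{Upper bound.} For $z<\min\{\lambda_1,s\}$,
$$\Pp_g(E)\le\E_g\exp\Big(-\sum_j\frac{(\lambda_j-s)g_j^2}{2(s-z)}\Big)=\prod_j\Big(\frac{s-z}{\lambda_j-z}\Big)^{1/2}.$$
Cut $[0,x]$ into intervals $[x'-\delta,x']$. When $\lambda_1$ lies in such an interval, take $z=x'-2\delta$. By (G2), we have $\frac1L\sum_j\ln(\lambda_j-z)\ge U(z)-\delta$, except on an event of probability $e^{-cM^2}$. By (G1), this interval contributes at most $\exp(-M(J(x',s)-o_\delta(1)))$ for $M$ large, where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $x'$. Since $J(x',s)\ge J(x,s)$, the upper bound follows.

\emph{Lower bound.} By (G1)--(G3), with probability $e^{-M(I_G(x)+o(1))}$ we have $\lambda_1\le x$, the $\lambda_j$ are bounded by a constant, and their empirical measure is within $o(1)$ of $\pi_y$. Fix such eigenvalues, and let $r=(s-x)/(s_+-x)<1$. For $j\ge2$, change the variance of $g_j$ to
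$$\frac{s-x}{\max\{\lambda_j,\lambda_-\}-x}.$$
By \eqref{stj}, the relative entropy of this change is
$$\frac L2\big(r-1+U(x)-\ln(s-x)+o(1)\big),$$
and under the new law $\frac1L\sum_{j\ge2}(\lambda_j-s)g_j^2\to(s-x)(1-r)$ in probability. Independently, $g_1^2\ge(1-r+\delta)L$ with probability $e^{-(1-r+\delta)L/2+o(L)}$, and in that case
$$(\lambda_1-s)g_1^2\le-(s-x)(1-r+\delta)L.$$
The usual change of measure inequality therefore gives
$$\ln\Pp_g(E)\ge-\frac L2\big(U(x)-\ln(s-x)+\delta+o(1)\big).$$
Letting $\delta\to0$ proves \eqref{joint}.

Now observe that $p_M(x,s)$ is non-increasing in $s$. Indeed, if the first column is multiplied by $c<1$, we may divide the first coordinate of a test vector by $c$, which increases its norm. Hence, for $s_-<s<t<s_+$,
\begin{gather*}
p_M(x,s)\,\Pp(\sigma\le s)\le\Pp(\lambda_1\le x,\sigma\le s),\\
\Pp(\lambda_1\le x,\sigma\le t)\le\Pp(\lambda_1\le x,\sigma\le s)+p_M(x,s)\,\Pp(\sigma\le t).
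\end{gather*}
By Cram\'er's theorem, $\frac1M\ln\Pp(\sigma\le s)\to-H_G(s)$ for $s<1$. Moreover $J(x,t)<J(x,s)$, so the first term on the right of the second line is negligible. Using \eqref{joint} and \eqref{JK}, and letting $t\downarrow s$, we get the proposition for $s\in(s_-,s_+)$.

The case $s\le s_-$ follows by monotonicity. So does the upper bound for $s\ge s_+$. The lower bound for $s\ge s_+$ follows from (G1), applied to the last $L-1$ columns. \qed

\section{Large deviation upper bounds}

\subsection{Proof of Lemma \ref{right}}
We claim that, uniformly over the matrices $0\preceq B\preceq I$,
\begin{equation}\label{quad}
\frac1L\big(\ip X{BX}-\Tr B\big)\to0\quad\text{in probability.}
\end{equation}
Let $u=\sqrt{t/L}\,B^{1/2}g$ with $t\in\{1,2\}$. Jensen's inequality gives $\E\|B^{1/2}g\|_R\le\E\|g\|_R$, so $\E\|u\|_R\to0$. Also $|u|^2-t\Tr B/L\to0$ in probability. Apply \eqref{fourier} with $w=0$ and $R=2$, and average over $g$. This gives
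$$\E e^{-t\ip X{BX}/2L}-e^{-t\Tr B/2L}\to0,\qquad t=1,2.$$
Thus $e^{-\ip X{BX}/2L}-e^{-\Tr B/2L}\to0$ in $L^2$, and \eqref{quad} follows.

Fix $\tau>0$, and let $T(A)=\Tr(A^TA/M+\tau)^{-1}$. If $Q$ is the resolvent built from all rows but one, adding the missing row $X$ decreases the trace by
$$\frac{\ip X{Q^2X}/M}{1+\ip X{QX}/M}\in[0,1/\tau].$$
By \eqref{quad}, this quantity is close in probability to a number which depends only on $Q$, and which is the same for a Gaussian row. The convergence is uniform in $Q$. Replacing the rows one at a time and using (G2), we obtain for every real $\vartheta$
$$\E e^{\vartheta T(A)}=e^{o(M)}\,\E e^{\vartheta T(G)}=\exp\Big(\vartheta L\int\frac{d\pi_y(\lambda)}{\lambda+\tau}+o(M)\Big).$$
As $\vartheta$ is arbitrary, $T(A)/L$ converges super-exponentially fast at speed $M$. The functions $(\lambda+\tau)^{-1}$ span a dense subspace of $C_0([0,\infty))$, so the same is true of the spectral average of any $f\in C_0([0,\infty))$. Take $f\ge0$ supported in $[0,x)$, with $\int f\,d\pi_y>0$. \qed

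\subsection{Proof of Proposition \ref{ub}}
Fix $D>I_G(x)$ and a small $\delta>0$, and let $M'=\lceil(1-\delta)M\rceil$.

\emph{Discretization.} We have $\Pp(|X|^2>\rho L)\le1/\rho$. The probability that more than $M-M'$ rows have squared norm above $\rho L$ is therefore at most $2^M\rho^{-\delta M}$. We choose $\rho\ge1$ so that this is at most $e^{-DM}$. Outside this event, some $M'$ rows form a submatrix $A'$ with $\|A'\|_{HS}^2\le\rho LM$.

Suppose that $|v|=1$ and $|Av|^2\le xM$. Round the coordinates of $v$, independently and without bias, to neighboring multiples of $\eta=\delta/\sqrt{\rho L}$. The result $\tilde v$ satisfies $|\tilde v-v|\le\delta$ and
$$\E|A'\tilde v|^2\le|A'v|^2+\eta^2\|A'\|_{HS}^2\le(x+\delta)M.$$
The set $\mathcal V=\{v\in\eta\mathbb Z^L:||v|-1|\le\delta\}$ has at most $e^{CM'}$ points, where $C=C(\delta,\rho)$. From now on let $A'$ consist of the first $M'$ rows. A union bound gives
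\begin{equation}\label{disc}
\Pp(\lm\le x)\le e^{-DM}+\binom M{M'}\Pp\Big(\min_{v\in\mathcal V}|A'v|^2\le(x+\delta)M\Big).
\end{equation}

\emph{Replacement.} Take $R$ and $\eps$ from Proposition \ref{repl}, and split each $v\in\mathcal V$ as $w+u$ by Lemma \ref{split}. For each $w\in\mathcal W$ that occurs, apply Proposition \ref{repl} to $A'$ and to the corresponding pairs $(1,u)$. Up to the errors stated there, we must bound the probability that
$$|A'w+Gu|^2\le(x+2\delta)M$$
for one of these $u$. Write $w=|w|\hat w$ with $|\hat w|=1$. Since $|w|^2+|u|^2\ge1-4\delta$, the test vector $(|w|,u)$ shows that the $M'\times(L+1)$ matrix $(A'\hat w,G)$ then has
$$\lm\le x':=\frac{x+2\delta}{(1-4\delta)(1-\delta)}.$$
This event has probability $\E\,p_{M'}(x',\sigma)$, where $\sigma=|A'\hat w|^2/M'$. The limiting aspect ratio is now $y'=y/(1-\delta)$, and we write $K'$ and $I'$ for the functions \eqref{K} and \eqref{I} with $y'$ in place of $y$.

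\emph{Conclusion.} Chernoff's bound gives $\Pp(\sigma\le s)\le e^{-M'H_{\hat w}(s)}$. For any integer $n$, by monotonicity,
$$\E\,p_{M'}(x',\sigma)\le\sum_{j=1}^ne^{-M'H_{\hat w}(j/n)}\,p_{M'}\Big(x',\frac{j-1}n\Big)+p_{M'}(x',1).$$
The function $K'(x',\cdot)$ is Lipschitz. By Proposition \ref{gauss} and Assumption \ref{A}(iii), letting $n\to\infty$ after $M$, the right side is at most $e^{-M'(I'(x')-o(1))}$, uniformly in $w$. Since $|\mathcal W|=e^{o(M)}$, inequality \eqref{disc} yields
$$\limsup_M\frac1M\ln\Pp(\lm\le x)\le h(\delta)+\delta-(1-\delta)\min\{D,I'(x')\}.$$
Finally, $K'(x',\cdot)\to K(x,\cdot)$ uniformly on $[0,1]$ as $\delta\to0$, so $I'(x')\to I(x)$. \qed

\section{Large deviation lower bounds}

We prove Proposition \ref{lb}. Fix $s\in(0,1]$ with $H(s)<\infty$, and a small $\delta>0$. Choose unit vectors $w=w_M$ with $H_w(s)\to H(s)$, and let $\sigma=|Aw|^2/M$.

\emph{Making $Aw$ short.} We need Cram\'er's lower bound for a law which depends on $M$:
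\begin{equation}\label{cramer}
\Pp(\sigma\le s+\delta)\ge e^{-M(H(s)+o(1))}.
\end{equation}
Let $s'=s+\delta/2$. The function $-\theta s'-\Lambda_w(\theta)$ is at most $H_w(s)-\theta\delta/2$. It therefore attains its maximum over $\theta\ge0$ at a point $\theta$ which stays bounded in $M$. Tilt each row by $e^{-\theta\ip Xw^2-\Lambda_w(\theta)}$. The tilted mean $\bar s$ of $\ip Xw^2$ satisfies $\bar s\le s'$ and $\theta\bar s=\theta s'$. The density of the tilt is at most $e^\theta$, so Assumption \ref{A}(i) gives the weak law of large numbers for $\sigma$ under the tilted law. Hence, for every $\eta>0$,
$$\Pp(|\sigma-\bar s|\le\eta)\ge(1-o(1))\,e^{M(\Lambda_w(\theta)+\theta\bar s-\theta\eta)}\ge(1-o(1))\,e^{-M(H_w(s)+\theta\eta)}.$$
This proves \eqref{cramer}.

\emph{The Gaussian model.} Let $G$ be $M\times L$, and let
$$E=\big\{\sigma\le s+\delta,\ \ \lm(Aw,G)\le x,\ \ \|G\|\le\rho\sqrt M\big\}.$$
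By \eqref{cramer}, Proposition \ref{gauss} and (G3), for $\rho$ large enough,
$$\Pp(E)\ge\exp\big(-M(H(s)+K(x,s+\delta)+o(1))\big).$$
On $E$, the matrix $(Aw,G)$ has norm at most $(\rho+2)\sqrt M$. We can thus fix $\eta>0$ such that, on $E$, any vector within distance $\eta$ of a unit minimizer has an image of squared norm at most $(x+\delta)M$. Choose $C$ with $(3/\eta)^{L+1}\le e^{CM}$, and $D>H(s)+I_G(x)+1$. Take $R$ and $\eps$ from Proposition \ref{repl}, and let
$$\mathcal S=\{(t,u):\ t^2+|u|^2=1,\ \|u\|_R\le\eps,\ |\ip wu|\le\eps\}.$$
Let $\mathcal P$ be a maximal $\eta$-separated subset of $\mathcal S$, so that $|\mathcal P|\le e^{CM}$.

For an orthogonal matrix $O$, the map $G\mapsto GO$ preserves both the law of $G$ and the event $E$. It sends a minimizer $(t,u)$ to $(t,O^Tu)$. If $O$ is Haar distributed, then $\E\|O^Tu\|_R\le\E\|g\|_R/\E|g|\to0$ and $\E\ip w{O^Tu}^2\le1/L$. Hence, given $E$, some minimizer lies in $\mathcal S$ with probability tending to one. It follows that $\Pp(\tilde m\le x+\delta)\ge\Pp(E)/2$ for $M$ large.

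\emph{Back to $A$.} Proposition \ref{repl} gives
$$\Pp(m\le x+2\delta)\ge\tfrac12e^{-\delta M}\Pp(E)-e^{-DM}.$$
On $\mathcal P$ we have $|tw+u|^2\ge1-2\delta$, so $m\le x+2\delta$ implies $\lm(A)\le x'$ if $\delta$ is small. We let $M\to\infty$, then $\delta\to0$, and optimize over $s$. \qed

\section{Study of the rate function}

We first note that $H(s)>0$ for $s<1$. Indeed, by uniform integrability there is $T$ such that $\E\min\{\ip Xw^2,T\}\ge(1+s)/2$ for all $M$ and $w$. Hoeffding's lemma then gives
$$\Lambda_w(\theta)\le-\theta(1+s)/2+\theta^2T^2/8.$$
Since $K(x,s)=I_G(x)$ for $s\ge1-y$, we deduce that
\begin{equation}\label{pos}
\min\{I_G(x),H(1-y)\}\le I(x)\le I_G(x),\qquad H(1-y)>0.
\end{equation}

\begin{proof}[Proof of Lemma \ref{reg}]
Continuity follows from that of $K$ on $(0,\lambda_-]\times[0,1]$. By \eqref{pos}, $I(\lambda_-)=0$ and $0<I<\infty$ on $(0,\lambda_-)$.

Let $0<x<x'<\lambda_-$. Put $s_1=s_-(x')$, and pick $s_0\in(s_-(x),s_1)$. For $s\ge s_0$ we have
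$$K(x,s)\ge K(x',s)+K(x,s_0),\qquad K(x,s_0)>0.$$
For $s\le s_0$, the convexity of each $H_w$ and the equality $H_w(1)=0$ give
$$H(s)\ge H(s_0)\ge\frac{1-s_0}{1-s_1}H(s_1)\ge\frac{1-s_0}{1-s_1}I(x').$$
Together these show that $I(x)>I(x')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
We have
\begin{equation}\label{gap}
I_G(x)-I(x)=\sup_{0<s\le1}\Big\{\int_s^1k(x,u)\,du-H(s)\Big\}.
\end{equation}
This is a continuous, non-negative and non-increasing function of $x$. By \eqref{pos} it vanishes near $\lambda_-$, which defines $x_c$. As $x\downarrow0$, the integral in \eqref{gap} increases to $\Gamma_y(s)$. Hence $x_c=0$ if and only if $H\ge\Gamma_y$.

By Legendre duality, $H_w\ge\Gamma_y$ on $(0,1]$ if and only if $\Lambda_w(\theta)\le-\frac{1-y}2\ln(1+2\theta)$ for all $\theta\ge0$. So \eqref{sharp} is sufficient. It is necessary for i.i.d. entries, because in that case $H\le H_w$ for every $w$.
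\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a), $\ip Xw$ has an atom at zero for $w=(e_1-e_2)/\sqrt2$. So \eqref{sharp} fails for large $\theta$.

In case (b), each $\ip Xw$ has a density bounded by an absolute constant, and an absolutely bounded fourth moment \cite{BGVV}. Therefore
$$\E e^{-\theta\ip Xw^2}\le\min\{C\theta^{-1/2},\,e^{-c\min\{\theta,1\}}\}\le(1+2\theta)^{-c'}$$
with absolute positive constants. Thus \eqref{sharp} holds when $1-y\le2c'$. Every subsequence has a further subsequence satisfying Assumption \ref{A}, and the rate function along it is $I_G$. This proves the claim.
\end{proof}

\section{Rademacher matrices}

In this section $S=\sum_jw_j\xi_j$, where the $\xi_j$ are independent uniform signs and $|w|=1$. Theorem \ref{rad} rests on a sharp inequality of Khinchin type.

\begin{prop}\label{khin}
For every $\theta\ge3/2$, $\ \E e^{-\theta S^2}\le\frac12(1+e^{-2\theta})$. Equality holds for $S=(\xi_1-\xi_2)/\sqrt2$.
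\end{prop}

\begin{proof}
The second step below adapts Haagerup's Fourier method \cite{Ha}, and the third adapts the induction of Nazarov and Podkorytov \cite{NP}.

\emph{Step 1: for a given $w$, it suffices to treat $\theta=3/2$.} For $\theta>3/2$, choose $a,b,c$ so that
$$q(u)=ae^{-3u/2}+b+cu-e^{-\theta u}$$
has a zero at $0$ and a double zero at $2$. Since $q''$ has at most one zero, Rolle's theorem shows that $q$ has no further zero, counting multiplicity, and that $a>0$. As $q(u)\to-\infty$ when $u\to-\infty$, we get $q\ge0$ on $[0,\infty)$. Hence
$$\E e^{-\theta S^2}\le a\,\E e^{-3S^2/2}+b+c,$$
with equality when $S^2$ is uniform on $\{0,2\}$. This proves the reduction.

\emph{Step 2: the case $\max_jw_j^2\le1/2$.} Let $\zeta$ be standard Gaussian, and discard the zero coefficients. By the arithmetic-geometric mean inequality,
$$\E e^{-3S^2/2}=\E\prod_j\cos(\sqrt3w_j\zeta)\le\sum_jw_j^2F(w_j^{-2}),\qquad F(p)=\E\big|\cos(\sqrt{3/p}\,\zeta)\big|^p.$$
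We have $F(2)=\frac12(1+e^{-3})$, and we show that $F(p)\le F(2)$ for $p\ge2$.

For $p\ge3$, the bound $|\cos z|^p\le\sum_{n\in\mathbb Z}e^{-p(z-n\pi)^2/2}$ gives
$$F(p)\le\frac12\Big(1+2\sum_{n\ge1}e^{-3\pi^2n^2/8}\Big)<\frac12(1+0.0495)<F(2).$$
For $2\le p\le3$, we use $|\cos z|^p\le\cos^2z-\frac{p-2}2\cos^2z\sin^2z$ to get
$$F(p)\le\frac12(1+e^{-6/p})-\frac{p-2}{16}(1-e^{-8}).$$
The right side is convex on $[2,3]$. It equals $F(2)$ at $p=2$, and is less than $0.51<F(2)$ at $p=3$.

\emph{Step 3: induction on the number of terms.} For $\omega\ge1/2$, define
$$\psi_\omega(v)=\begin{cases}\frac12+e^{-6\omega}\big(1-\frac12e^{-3(\omega-v)}\big),&0\le v\le\omega,\\[2pt]\frac12\big(1+e^{-3(\omega+v)}\big),&v\ge\omega.\end{cases}$$
Its derivative is $-\frac32e^{-6\omega-3|v-\omega|}$. Consequently,
\begin{equation}\label{conc}
\psi_\omega(v+d)+\psi_\omega(v-d)\le2\psi_\omega(v)\qquad\text{for }0\le d\le v\le\omega.
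\end{equation}
We prove by induction on $n\ge1$ that the proposition holds for sums of $n+1$ terms, and that
\begin{equation}\label{ind}
\E e^{-\frac32(\sqrt\omega+S')^2}\le\psi_\omega(v)
\end{equation}
for all $\omega\ge1/2$ and all Rademacher sums $S'$ with $n$ terms and any variance $v$.

Suppose first that $v\le\omega$. The case $n=1$ of \eqref{ind} is Step 4 below. For $n\ge2$, condition on the product of two of the signs, with coefficients $r$ and $r'$. This turns $S'$ into a sum of $n-1$ terms, with variance $v\pm2rr'$. So \eqref{ind} follows from the induction hypothesis and \eqref{conc}.

Next let $S$ have $n+1$ terms. By Step 2 we may assume that $\omega=w_1^2\ge1/2$. With $z=e^{-3(2\omega-1)}$, the case just proved gives
$$\E e^{-3S^2/2}\le\psi_\omega(1-\omega)=\tfrac12+e^{-3}\big(z-\tfrac12z^2\big)\le\tfrac12(1+e^{-3}).$$
By Step 1, the proposition holds for $n+1$ terms. Applying it with $\theta=\frac32(\omega+v)$ gives \eqref{ind} for $v\ge\omega$, which closes the induction.

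\emph{Step 4: inequality \eqref{ind} for $S'=\pm(1-\delta)\sqrt\omega$, with $0\le\delta\le1$.} Put $\alpha=3\omega/2\ge3/4$ and $\eta=e^{-4\alpha}$. After multiplication by $2e^{\alpha\delta^2}$, the inequality becomes
$$\eta\big(e^{4\alpha\delta}+e^{-4\alpha\delta+3\alpha\delta^2}-2\big)\le(1+2\eta)(e^{\alpha\delta^2}-1).$$
We have $e^{-4\alpha\delta+3\alpha\delta^2}\le e^{-4\alpha\delta}+3\alpha\delta^2$, because both exponents are non-positive. It therefore suffices to show that
$$\eta\Big(\frac{2\cosh(4\alpha\delta)-2}{\delta^2}+3\alpha\Big)\le(1+2\eta)\Big(\alpha+\frac{\alpha^2\delta^2}2\Big).$$
As functions of $\delta^2$, the left side is convex and the right side is affine, so we only check the endpoints. At $\delta=0$ the inequality is $16\alpha+1\le e^{4\alpha}$, which holds for $\alpha\ge3/4$. At $\delta=1$ it is
$$(1-\eta)^2+3\alpha\eta\le(1+2\eta)(\alpha+\alpha^2/2).$$
This follows from $(1-\eta)^2\le1-\eta$, $\ \alpha+\alpha^2/2\ge1$ and $3\alpha-1\le2\alpha+\alpha^2$.
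\end{proof}

\begin{proof}[Proof of Theorem \ref{rad}]
Let $H_2(s)=\ln2-h(s/2)$, so that $H\le H_2$. The supremum defining $H_2(s)$ is attained at the point $\theta$ with $s=2/(1+e^{2\theta})$. By Proposition \ref{khin},
\begin{equation}\label{small}
H(s)=H_2(s)\qquad\text{for }0<s\le s_0:=\frac2{1+e^3}.
\end{equation}
We claim that
\begin{equation}\label{large}
H(s)\ge\Gamma_{1/5}(s)\qquad\text{for }s_0\le s\le1.
\end{equation}
Here $\Gamma_{1/5}(s)=\frac12(s-\frac45-\frac45\ln\frac{5s}4)$ for $s\le4/5$, and $\Gamma_{1/5}(s)=0$ for $s\ge4/5$.

Proposition \ref{khin} at $\theta=3/2$ gives $H(s)\ge\ell(s):=\ln\frac2{1+e^{-3}}-\frac32s$. One computes
$$\ell(s_0)>0.502>0.501>\Gamma_{1/5}(s_0),\qquad\ell(0.36)>0.104>0.1>\Gamma_{1/5}(0.36).$$
As $\Gamma_{1/5}$ is convex, \eqref{large} holds on $[s_0,0.36]$.

For larger $s$ we use $\E S^4\le3$. The quadratic polynomial which interpolates $e^{-\theta u}$ at $0$, and to first order at $3$, lies above it on $[0,\infty)$ and has a non-negative leading coefficient. Hence
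$$\E e^{-\theta S^2}\le\tfrac23+\tfrac13e^{-3\theta}\le e^{-\theta+\theta^2},$$
where the last step holds because the logarithm of the middle term has second derivative at most $2$ for $\theta\ge0$. Thus $H(s)\ge(1-s)^2/4$. The difference $(1-s)^2/4-\Gamma_{1/5}(s)$ is positive at $0.36$ and at $4/5$. Its derivative $(s^2-2s+\frac45)/(2s)$ changes sign once between these points, from positive to negative. This proves \eqref{large}.

Let $y\ge1/5$ and $s\ge s_0$. Then $H(s)\ge\Gamma_y(s)\ge\int_s^1k(x,u)du$, so
$$H_2(s)+K(x,s)\ge H(s)+K(x,s)\ge I_G(x),$$
with equalities at $s=1$. Together with \eqref{small}, this gives \eqref{Irad}.

Now let $y$ be arbitrary. The right side of \eqref{Irad} lies between $I(x)$ and $I_G(x)$, so \eqref{Irad} holds for $x\ge x_c$. It is also at most $\ln2$, while $K(x,s)\to\infty$ as $x\downarrow0$ for every fixed $s>0$. For small $x$, only the values $s\le s_0$ can therefore contribute, and \eqref{small} gives \eqref{Irad}. The same remark shows that $I(0)=H_2(0)=\ln2$. Finally, $x_c>0$ by Corollary \ref{cor}.
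\end{proof}

\section{Appendix: Proof of Proposition \ref{ex}}

\subsection{Independent entries}
Let $\xi$ be an entry. Write $\xi$ as the sum of a bounded centered variable and a centered variable of small variance. Then $\ip Xw$ is the sum of a term with uniformly bounded fourth moment and a term which is uniformly small in $L^2$. This gives (i). Condition (iii) and the formula for $H$ hold because $\inf_{|w|=1}H_w$ is non-increasing in the dimension.

For (ii), let $r(t)=\E[(\xi-it)e^{it\xi}]$. We have $|r(t)|\le2|t|$, and $\omega(\eta):=\sup_{0<|t|\le\eta}|r(t)/t|$ tends to zero with $\eta$. By independence,
$$\|g\|_R\le\sup_{|v|\le R}\sum_j|g_j|\,|r(v_j)|\le\omega(\eta)R\,|g|+\frac{2R^2}\eta\max_j|g_j|.$$
We take expectations, divide by $\sqrt L$, and let $L\to\infty$ and then $\eta\to0$.

\subsection{Log-concave rows}
We use two facts. First, $\E e^{c|\ip Xw|}\le2$ for all unit $w$, with an absolute constant $c>0$ \cite{BGVV}. This gives (i). Second, $X$ satisfies the Poincar\'e inequality $\operatorname{Var}f(X)\le P\,\E|\nabla f(X)|^2$ with $1\le P=O(\ln L)$ \cite{Kl}. Only $P=L^{o(1)}$ will be needed.

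\emph{Norms of the cumulants.} Let $\Psi(z)=\ln\E e^{\ip zX}$, and let $\kappa_n$ be the $n$-th cumulant tensor. We write $\|\cdot\|_{j,n}$ for the operator norm of a tensor of order $j+n$, viewed as an $L^j\times L^n$ matrix. Define the Appell polynomials $Q_n$, with values in symmetric tensors, by
$$e^{\ip zX-\Psi(z)}=\sum_{n\ge0}\frac1{n!}\ip{Q_n(X)}{z^{\otimes n}}.$$
They are centered for $n\ge1$, and $\partial_j\ip{Q_n}T=n\ip{Q_{n-1}}{T(e_j,\cdot)}$ for symmetric $T$. The Poincar\'e inequality and induction on $n$ give
$$\E\ip{Q_n(X)}T^2\le P^n(n!)^2\|T\|_{HS}^2.$$
Now expand in $z$ the identities
$$\E\big[Xe^{\ip zX-\Psi(z)}\big]=\nabla\Psi(z),\qquad\E\big[XX^Te^{\ip zX-\Psi(z)}\big]=\nabla^2\Psi(z)+\nabla\Psi(z)\nabla\Psi(z)^T.$$
The first gives $\kappa_{n+1}=\E[X\otimes Q_n]$, so $\|\kappa_{n+1}\|_{1,n}=L^{o(1)}$ by Cauchy--Schwarz. Since $Q_2=XX^T-I$, the second gives, for $n\ge1$,
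$$\E[Q_2\otimes Q_n]=\kappa_{n+2}+\sum_{l=1}^{n-1}\binom nl\operatorname{Sym}(\kappa_{l+1}\otimes\kappa_{n-l+1}).$$
In the last terms, each factor carries one of the first two indices, and $\operatorname{Sym}$ averages over the permutations of the other $n$ indices. Such a term has $\|\cdot\|_{2,n}$ norm at most $\|\kappa_{l+1}\|_{1,l}\|\kappa_{n-l+1}\|_{1,n-l}$. Hence $\|\kappa_{n+2}\|_{2,n}=L^{o(1)}$ as well.

\emph{A Gaussian direction has small mixed cumulants.} Fix $n\ge2$. Let $B_j$ be $\kappa_{n+1}(e_j,\cdot)$, viewed as an $L\times L^{n-1}$ matrix, and let $B=\sum_jg_jB_j$. The matrices $\Sigma_1=\sum_jB_jB_j^T$ and $\Sigma_2=\sum_jB_j^TB_j$ have norms $\|\kappa_{n+1}\|_{1,n}^2$ and $\|\kappa_{n+1}\|_{2,n-1}^2$. They have the same trace, which is at most $L\|\Sigma_1\|$. By Wick's formula and Cauchy--Schwarz,
$$\E\Tr(BB^T)^2\le\Tr\Sigma_1^2+2\Tr\Sigma_2^2\le L^{1+o(1)}.$$
It follows that
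\begin{equation}\label{cum}
\E\sup_{|v|=1}|\kappa_{n+1}(g,v,\dots,v)|\le\E\|B\|\le L^{1/4+o(1)}.
\end{equation}

\emph{Conclusion.} For $|u|\le2$ and $|v|=1$, let
$$f_{u,v}(z)=\E\big[(\ip Xu-z\ip vu)\,e^{z\ip Xv}\big].$$
Then $\|u\|_R$ is the supremum of $|f_{u,v}(ir)|$ over $|v|=1$ and $|r|\le R$. These functions are analytic and locally bounded on the strip $|\Re z|<c/2$, uniformly in $u$, $v$ and the law of $X$. Near the origin,
$$f_{u,v}(z)=e^{\Psi(zv)}\sum_{n\ge2}\frac{z^n}{n!}\kappa_{n+1}(u,v,\dots,v).$$
If each of these cumulants tends to zero along a sequence, then so does each Taylor coefficient of $f_{u,v}$. By Montel's theorem, $f_{u,v}$ then tends to zero on compact subsets of the strip. Consequently, for all $R,\eps>0$ there are $n_0$ and $\eta>0$ such that $\|u\|_R\le\eps$ whenever $|u|\le2$ and
$$\sup_{|v|=1}|\kappa_{n+1}(u,v,\dots,v)|\le\eta\qquad\text{for }2\le n\le n_0.$$
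By \eqref{cum}, $\|g\|_R/\sqrt L\to0$ in probability. Since $\|g\|_R\le(1+R)|g|$, the convergence also holds in mean, which is (ii). \qed

\begin{thebibliography}{99}
\small

\bibitem{ALPT} R. Adamczak, A. Litvak, A. Pajor and N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{AGZ} G. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{Au} F. Augeri, Large deviations principle for the largest eigenvalue of Wigner matrices without Gaussian tails, \emph{Electron. J. Probab.} 21 (2016).

\bibitem{AGH} F. Augeri, A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of sub-Gaussian matrices, \emph{Comm. Math. Phys.} 383 (2021).

\bibitem{BY} Z. D. Bai and Y. Q. Yin, Limit of the smallest eigenvalue of a large dimensional sample covariance matrix, \emph{Ann. Probab.} 21 (1993).

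\bibitem{BDG} G. Ben Arous, A. Dembo and A. Guionnet, Aging of spherical spin glasses, \emph{Probab. Theory Related Fields} 120 (2001).

\bibitem{BC} C. Bordenave and P. Caputo, A large deviation principle for Wigner matrices without Gaussian tails, \emph{Ann. Probab.} 42 (2014).

\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H. Vritsiou, \emph{Geometry of Isotropic Convex Bodies}, Amer. Math. Soc., 2014.

\bibitem{CT} D. Chafa\"i and K. Tikhomirov, On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence, \emph{Probab. Theory Related Fields} 170 (2018).

\bibitem{Ch} S. Chatterjee, A generalization of the Lindeberg principle, \emph{Ann. Probab.} 34 (2006).

\bibitem{CDG} N. Cook, R. Ducatez and A. Guionnet, Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices, arXiv:2302.14823.

\bibitem{DS} K. Davidson and S. Szarek, Local operator theory, random matrices and Banach spaces, in \emph{Handbook of the Geometry of Banach Spaces, Vol. I}, North-Holland, 2001.

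\bibitem{El} R. Eldan, Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{FS} O. Feldheim and S. Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{FHK} A. Fey, R. van der Hofstad and M. Klok, Large deviations for eigenvalues of sample covariance matrices, with applications to mobile communication systems, \emph{Adv. in Appl. Probab.} 40 (2008).

\bibitem{GNR} F. Gamboa, J. Nagel and A. Rouault, Sum rules via large deviations, \emph{J. Funct. Anal.} 270 (2016).

\bibitem{GH} A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, \emph{Ann. Probab.} 48 (2020).

\bibitem{GHR} A. Guionnet, J. Husson and J. Reker, Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices, arXiv:2610.25353.

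\bibitem{Ha} U. Haagerup, The best constants in the Khintchine inequality, \emph{Studia Math.} 70 (1981).

\bibitem{Han} Y. Han, Large deviations of the spectral radius of iid subgaussian random matrices, arXiv:2610.05498.

\bibitem{HP} F. Hiai and D. Petz, Eigenvalue density of the Wishart matrix and large deviations, \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 1 (1998).

\bibitem{HM} J. Husson and B. McKenna, Large deviations for the largest eigenvalue of generalized sample covariance matrices, \emph{Electron. J. Probab.} 29 (2024).

\bibitem{KP} E. Katzav and I. P\'erez Castillo, Large deviations of the smallest eigenvalue of the Wishart--Laguerre ensemble, \emph{Phys. Rev. E} 82 (2010).

\bibitem{Kl} B. Klartag, Logarithmic bounds for isoperimetry and slices of convex sets, \emph{Ars Inven. Anal.} (2023).

\bibitem{LPRT} A. Litvak, A. Pajor, M. Rudelson and N. Tomczak-Jaegermann, Smallest singular value of random matrices and geometry of random polytopes, \emph{Adv. Math.} 195 (2005).

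\bibitem{Li} G. Livshyts, The smallest singular value of heavy-tailed not necessarily i.i.d. random matrices via random rounding, \emph{J. Anal. Math.} 145 (2021).

\bibitem{NP} F. Nazarov and A. Podkorytov, Ball, Haagerup, and distribution functions, in \emph{Complex Analysis, Operators, and Related Topics}, Birkh\"auser, 2000.

\bibitem{OT} S. Oymak and J. Tropp, Universality laws for randomized dimension reduction, with applications, \emph{Inf. Inference} 7 (2018).

\bibitem{RV} M. Rudelson and R. Vershynin, Smallest singular value of a random rectangular matrix, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{St} M. Stojnic, An RDT based approach to large deviations of Wishart and Wigner matrices spectral edges, arXiv:2606.25501.

\bibitem{Ti} K. Tikhomirov, The limit of the smallest singular value of random matrices with i.i.d. entries, \emph{Adv. Math.} 284 (2015).

\end{thebibliography}

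\end{document}
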